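\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\title{Monochromatic Patches in Rotor-Router Aggregation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the final rotors of rotor-router aggregation in $\Z^2$, started from $\pi r^2$ particles at the origin with all rotors aligned. Levine observed in 2007 that the rotors form monochromatic patches near the points $r(1+2\zeta)^{-1/2}$, where $\zeta$ is a Gaussian integer. We prove that the patches exist, that they occur nowhere else in the bulk, and we find their size up to a constant factor. Near a site $x$ the aggregate is divided into patches whose radius has order
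\[ \left( \dist\left(r^2/x^2,\,1+2\Z[i]\right) + r|x|^{-3/2} \right)^{-1}. \]
In particular the largest patches have radius of order $\sqrt r$, and the fraction of sites at the center of a patch of radius $t$ has order $t^{-2}$. For several point sources the same law holds, with $r^2/x^2$ replaced by minus the derivative of the Schwarz function of the limiting quadrature domain.
\end{abstract}

\section{Introduction}

\subsection{A Single Point Source}

Identify $\Z^2$ with $\Z[i]\subset\C$, and place at each site a \emph{rotor} pointing south. Release $n=\pi r^2$ particles from the origin, one after another. A particle stops when it finds an unoccupied site. At an occupied site it turns the rotor counterclockwise by a right angle and follows it for one step. This is Propp's \emph{rotor-router aggregation} \cite{Kleber}. The other initial directions, and clockwise rotation, are obtained by symmetries of the lattice.

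The set of occupied sites is close to a disc of radius $r$. Levine and Peres proved this in \cite{Lev,LP09}, and later reduced the error in the radius to $O(\log r)$ \cite{LP17}. Much less is known about the inside of the disc. When each site is colored by its final rotor, the picture shows an array of single-colored patches; see \cite{FL} for very large simulations. In his thesis, Levine \cite[\S5.1]{Lev} noticed that the map $x\mapsto r^2/x^2$ sends the patches to the lattice
\[ \Lambda = 1+2\Z[i], \]
and posed the problem of explaining this. To our knowledge, it has not been proved that large patches exist at all.

To see where $\Lambda$ comes from, consider the \emph{odometer}
\[ u(x)=\text{number of exits from } x. \]
The color of $x$ is $u(x)$ modulo $4$. To leading order, $u$ is the function
\[ w(x)=|x|^2-r^2-2r^2\log(|x|/r), \]
whose Taylor series at $x$ has quadratic part $|z|^2+\Re(\omega(x)z^2)$, where
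\[ \omega(x)=r^2/x^2 . \]
On a monochromatic patch the second differences of $u$ are multiples of $4$. The quadratic part has this property exactly when $\omega(x)\in\Lambda$.

This calculation can be turned into a proof that large patches do not occur elsewhere. It gives no reason for them to occur at $\Lambda$. Indeed, the estimate available for $u-w$ is of order $r$, and we need to know $u$ modulo $4$. Our main result shows that the necessary condition is also sufficient, at every scale. Write $B(x,t)$ for the open disc of radius $t$ about $x$, and $B_t=B(0,t)$. Let
\[ \rho(x)=\text{distance from $x$ to the nearest site of a different color}, \]
and let
\begin{equation}\label{ell}
\ell(x)=\Big(\dist(\omega(x),\Lambda)+|\omega'(x)|^{1/2}\Big)^{-1}.
\end{equation}

\begin{theorem}\label{main}
Fix $\theta>0$. There is a constant $C$ such that for all sufficiently large $n$, and all sites $x$ with $2r^{2/3}\le|x|\le(1-\theta)r$:
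\begin{enumerate}
\item[(a)] $\rho(x)\le C\ell(x)$.
\item[(b)] For every $t\ge1$, at most $Ct\,\ell(x)$ sites $y\in B(x,\ell(x))$ have $\rho(y)\le t$.
\end{enumerate}
\end{theorem}

The disc in (b) contains about $\pi\ell(x)^2$ sites. So the boundaries between colors have total length $O(\ell(x))$ there, and most of the disc is filled by patches of the largest size that (a) allows.

\begin{corollary}\label{cor}
There are absolute constants $c,C>0$ such that for all sufficiently large $n$:
\begin{enumerate}
\item[(i)] Let $\omega_0\in\Lambda$ with $1<|\omega_0|\le r^{2/3}/5$, and let $s=r^{1/2}|\omega_0|^{-3/4}$. The maximum of $\rho$ over the sites within distance $s$ of either point $\pm r\omega_0^{-1/2}$ lies between $cs$ and $Cs$.
\item[(ii)] For $1\le t\le c\sqrt r$, the number of sites with $r/2\le|x|\le 3r/4$ and $\rho(x)>t$ lies between $cn/t^2$ and $Cn/t^2$.
\end{enumerate}
\end{corollary}

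Ostojic \cite{Ost} used the map $1/x^2$ to study the patches of the abelian sandpile. Those patches are macroscopic, and they are now understood through the scaling limit of the odometer \cite{PS13,LPS,PS20}. The rotor patches are too small to appear in the scaling limit $w$. The closest earlier work on rotors is by Dandekar and Dhar \cite{DD}, who considered walkers sent through a periodic background of rotors. Starting from the observed division of their patterns into monochromatic polygons, they related the sizes of the polygons to tilings by squares. Here the division into patches is what we prove.

\subsection{Multiple Point Sources}

Fix distinct $z_1,\dots,z_N\in\C$ and $\alpha_1,\dots,\alpha_N>0$, and start $\lfloor\alpha_ir^2\rfloor$ particles at the site closest to $rz_i$. After division by $r$, the occupied set converges to the smash sum $D$ of the discs of area $\alpha_i$ centered at $z_i$ \cite[\S1.3]{Lev}, \cite{LP10}. By \cite[\S3.5]{Lev}, the open set $D$ satisfies $\int_D h\le\sum_i\alpha_ih(z_i)$ for all integrable superharmonic functions $h$ on $D$. Hence
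\[ w_1(z)=\frac2\pi\int_D\log|z-y|\,dy-\frac2\pi\sum_i\alpha_i\log|z-z_i| \]
is nonnegative and vanishes outside $D$. Set $w(z)=r^2w_1(z/r)$ and $\omega=\partial_z^2w$. The function $\omega$ is meromorphic in $rD$, and equals $-S'$, where $S=\bar z-\partial_zw$ is the Schwarz function of $rD$. Taking $N=1$, $z_1=0$ and $\alpha_1=\pi$ recovers the previous definitions.

\begin{theorem}\label{multi}
Let $\mathcal K$ be a compact subset of $\{w_1>0\}-\{z_1,\dots,z_N\}$ on which $\partial_z^3w_1$ does not vanish, and define $\ell$ by \eqref{ell}. There is a constant $C$ such that (a) and (b) of Theorem~\ref{main} hold for all sufficiently large $r$ and all sites $x\in r\mathcal K$.
\end{theorem}

Both theorems are reduced in section~\ref{basic} to a statement about integer-valued functions whose rotor flow has no sources. That statement is proved in section~\ref{steady}, in three steps. First, comparison with affine functions shows that the odometer and its stream function obey a discrete argument principle. This bounds the number and length of their level lines. Second, a fixed point argument in the plane of slopes shows that the flow is locally constant, except on boundedly many levels. Third, where the flow is constant the rotors form a domino tiling, and we show that this tiling consists mostly of brickwork.

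\section{Basic Estimate}\label{basic}

\subsection{Flows}

Let $e_1,e_2,e_3,e_4$ be the directions east, north, west and south. Among the first $t$ exits from a site, the number in direction $e_j$ is
\[ h_j(t)=\lfloor (t-j)/4\rfloor+1, \qquad j=1,2,3,4. \]
We use this formula for all $t\in\Z$, and read the subscripts of $e$ and $h$ modulo $4$. For an integer-valued function $v$, the \emph{color} of $y$ is $v(y)$ modulo $4$, the \emph{rotor} at $y$ is $e_{v(y)}$, and the \emph{flow} of $v$ is
\[ \kappa_v(y,y+e_j)=h_j(v(y))-h_{j+2}(v(y+e_j)). \]
For neighbors $y\sim y'$ and integer-valued $H$ we have
\begin{align}
&\big|\kappa_v(y,y')-\tfrac14(v(y)-v(y'))\big|\le\tfrac32, \label{flowgrad}\\
&\kappa_{v+4H}(y,y')=\kappa_v(y,y')+H(y)-H(y'). \label{gauge}
\end{align}
The first of these is the odometer estimate of \cite[\S2.4]{Lev}.

Call $v$ \emph{steady} in a disc if the total flow out of each site is zero, and no two neighboring rotors point at each other. A steady function has a \emph{stream function} $\psi$. This is an integer-valued function on faces, unique up to a constant, such that
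\[ \kappa_v(y,y')=\psi(\text{right})-\psi(\text{left}), \]
where the two faces are those on either side of the directed edge $(y,y')$. We identify faces with their centers.

Write $\Delta f(y)=\frac14\sum_{y'\sim y}f(y')-f(y)$. We need two standard facts. If $f$ is harmonic in a disc of radius $s$, its differences of order $k$ at the center are $O(s^{-k}\max|f|)$ \cite[Theorem 1.7.1]{Lawler}. The potential kernel $a$, which solves $\Delta a=\delta_0$, satisfies
\begin{equation}\label{kernel}
a(y)=\frac2\pi\log|y|+a_0+b(y)+O(|y|^{-4}),
\end{equation}
where $b$ is smooth away from $0$ and homogeneous of degree $-2$ \cite{FU,KS}.

\begin{lemma}\label{hodge}
Let $R$ be an antisymmetric function on directed edges, with $|R|\le1$, supported in a disc of radius $s\ge1$. There are functions $E$ on sites and $\widetilde E$ on faces, both $O(s)$, with
\[ R(y,y')=E(y')-E(y)+\widetilde E(\text{\rm right})-\widetilde E(\text{\rm left}). \]
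On any disc of radius $L\ge1$, the function $E$ differs from an affine function by $O(L)$.
\end{lemma}

\begin{proof}
Let $E$ be the convolution of $a/4$ with $\sum_{y'\sim y}R(y,y')$. Define $\widetilde E$ in the same way on the dual lattice, from the circulation of $R$. The difference of the two sides has no divergence and no circulation, and tends to zero at infinity, so it vanishes.

By \eqref{kernel}, an edge at distance $q$ contributes $O(1/(1+q))$ to $E$ and to $\widetilde E$. On a disc of radius $L\le q/2$, its contribution is affine up to an error $O(L^2/q^3)$. Sum these bounds over edges.
\end{proof}

\subsection{Expansion of the Odometer}

Let $x$ be a site as in Theorem~\ref{main} or~\ref{multi}. In this section constants may depend on $\theta$, or on $\mathcal K$ and the sources. For large $r$ we have $|\omega'(x)|\le\frac14$, and hence $\ell(x)\ge\frac12$. Fix $T\ge6$ and a point $\omega_0\in\Lambda$ closest to $\omega(x)$. Let
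\[ L=\lceil T\ell(x)\rceil,\qquad P(z)=c_2z^2+c_3z^3,\qquad c_2=\omega(x)-\omega_0,\qquad c_3=\omega'(x)/3 . \]
From \eqref{ell} we have
\begin{equation}\label{size}
T/2\le|c_2|L+|c_3|L^2\le T^2.
\end{equation}

The next lemma removes the quadratic part of $u$ without changing any colors. A similar use of integer-valued quadratics appears for the sandpile in \cite{LPS}.

\begin{lemma}\label{expansion}
There is a constant $C_0$, independent of $T$, with the following property. For $r$ sufficiently large depending on $T$, there is a function $v$, steady in $B_{20L}$, such that $v(z)\equiv u(x+z)\pmod4$ and
\begin{equation}\label{close}
|v-\Re P|\le C_0L,\qquad|4\psi-\Im P|\le C_0L\qquad\text{in }B_{10L}
\end{equation}
for a suitable stream function $\psi$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the initial configuration and $A$ the final occupied set. By the shape theorems cited above, $A\subset B_{Cr}$. The flow of $u$ out of $y$ is $\sigma(y)-1_A(y)$. Apply Lemma~\ref{hodge} to $4\kappa_u(y,y')+u(y')-u(y)$, which is bounded by \eqref{flowgrad}. This gives $E=O(r)$ with $\Delta(u-E)=1_A-\sigma$.

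Let $\mu(y)$ be the area of the part of $rD$ lying in the unit square centered at $y$, and let $W=a*(\mu-\sigma)$. By \eqref{kernel}, in $B_{Cr}$ we have
\[ a*\mu=V+O(r),\qquad V(y):=\int_{rD}\Big(\frac2\pi\log|y-z|+a_0\Big)dz . \]
For a small fixed $\delta$, it follows that $W\ge r^2$ within distance $\delta r$ of the sources, and that $W=w+O(r)$ in the rest of $B_{Cr}$. In particular $W\ge-Cr$, and $W\le Cr$ wherever $\mu<1$.

The function $\xi=u-E-W$ satisfies $\Delta\xi=1_A-\mu$. It is subharmonic where $u>0$, and at most $Cr$ where $u=0$. It is superharmonic where $\mu=1$, and at least $-Cr$ where $\mu<1$. By the maximum principle, $\xi=O(r)$. Therefore $u>0$ on a disc $B(x,cr)$, and $\xi$ is harmonic there.

Now write
\[ u=E+(\xi+a*\mu-V)+(V-a*\sigma), \]
and consider the three terms on $B(x,20L)$. Note that $L=O(T\sqrt r)$.

The first term is affine up to $O(L)$, by Lemma~\ref{hodge}. The second is $O(r)$ and has Laplacian $O(r^{-2})$ on $B(x,cr)$, so it is affine up to $O(1+L^2/r)$. By \eqref{kernel}, the third equals $w$ plus an affine function, up to $O(1+L^2/r+L^2r^2d^{-4})$, where $d$ is the distance from $x$ to the sources. The cubic Taylor polynomial of $w$ at $x$ has error $O(L^4r^2d^{-4})$. Since $d\ge2r^{2/3}$ and $L=O(Td^{3/2}/r)$, all these errors are $O(L)$ for large $r$, with a constant independent of $T$. Thus
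\[ u(x+z)=|z|^2+\Re(\omega_0z^2)+\Re P(z)+\text{affine}+O(L),\qquad|z|<20L. \]

Write $\omega_0=1+2j+2ki$ and $z=y_1+iy_2$, and let
\[ H(z)=(1+j)\frac{y_1(y_1+1)}2-j\,\frac{y_2(y_2+1)}2-k\,y_1y_2 . \]
Then $H$ is integer-valued, $4\Delta H=1$, and $4H-|z|^2-\Re(\omega_0z^2)$ is linear. After adding an integer affine function to $H$, the function $v(z)=u(x+z)-4H(z)$ equals $\Re P+O(L)$ in $B_{20L}$.

The flow of $u$ out of each site of $B(x,20L)$ is $-1$. By \eqref{gauge}, the flow of $v$ out of each site is zero. Suppose two neighbors in this disc had final rotors pointing at each other. The later of their two last exits would send a particle to an occupied site which never emits again. This is impossible, so $v$ is steady.

Finally, let $f=v-\Re P$ and $g=4\psi-\Im P$. By \eqref{flowgrad} and the Cauchy--Riemann equations for $P$, the quantity
\[ R(y,y')=f(y')-f(y)+g(\text{right})-g(\text{left}) \]
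is bounded in $B_{20L}$. Apply Lemma~\ref{hodge} to its restriction to this disc, obtaining $E'$ and $\widetilde E'$ of size $O(L)$. The functions $f-E'$ and $g-\widetilde E'$ are then discrete harmonic conjugates. Since $f-E'=O(L)$, the increments of both are $O(1)$ in $B_{10L}$. So $g$ has oscillation $O(L)$ there.
\end{proof}

\subsection{Proof of Theorems~\ref{main} and~\ref{multi}}

Call an edge \emph{bichromatic} if its endpoints have different colors. The following result is proved in section~\ref{steady}.

\begin{prop}\label{structure}
For every $C_0$ there is a constant $K$ with the following property. Let $L$ be a positive integer, and let $v$ be steady in $B_{10L}$ and satisfy \eqref{close}, where $P=c_2z^2+c_3z^3$ and
\[ K\le|c_2|L+|c_3|L^2\le K'. \]
Then for $1\le t\le L$, at most $CtL$ sites of $B_L$ lie within distance $t$ of a bichromatic edge. The constant $C$ depends only on $C_0$ and $K'$.
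\end{prop}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{multi}]
For (b), take $T=\max(6,2K)$ and combine \eqref{size}, Lemma~\ref{expansion} and Proposition~\ref{structure}. The case $t>L$ is trivial.

For (a), suppose that $B(x,L)$ is monochromatic. Then $\kappa_v$ differs from $-\frac14\nabla v$ by a constant vector in $B_L$, so $v$ is harmonic in $B_{L-1}$. Since $P$ has degree at most $3$, the function $\Re P$ is also discrete harmonic. By \eqref{close}, the second and third differences of $v-\Re P$ at the origin are $O(L^{-1})$ and $O(L^{-2})$ respectively. All differences of $v$ lie in $4\Z$.

The third differences of $\Re P$ include $\Re(6c_3)$ and $-\Im(6c_3)$, and $|6c_3|\le\frac12$. Hence $c_3=O(L^{-2})$. The second differences include $\Re(2c_2)$ and $-\Im(2c_2)$, up to $O(|c_3|)$. These lie in $[-2,2]$ by the choice of $\omega_0$, so $c_2=O(L^{-1})$. The constants do not depend on $T$, so this contradicts \eqref{size} for a suitable fixed $T$. Thus $\rho(x)\le L$.
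\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Take $\theta=1/4$. In (i), the site $x$ closest to $\pm r\omega_0^{-1/2}$ has $\dist(\omega(x),\Lambda)=O(|\omega'(x)|)$, so $\ell(x)$ has order $s$. The lower bound follows from (b), with $t$ a small multiple of $s$. The upper bound follows from (a), since $\ell\le|\omega'|^{-1/2}$.

In (ii), part (a) shows that $\rho(x)>t$ forces $\dist(\omega(x),\Lambda)\le C/t$. This holds at $O(n/t^2)$ sites of the annulus. Conversely, for a small constant $c'$, every site $x$ within distance $c'r/t$ of $r(1+2i)^{-1/2}$ has $\ell(x)$ at least a large multiple of $t$. By (b), at least half of the sites in $B(x,\ell(x))$ then have $\rho>t$. By the Vitali covering lemma, some disjoint family of these discs has total area at least $cn/t^2$.
\end{proof}

\section{Steady Functions}\label{steady}

This section contains the proof of Proposition~\ref{structure}. Constants in $O(\cdot)$ may now depend on $C_0$ and $K'$. We may assume that $L$ is large compared with all such constants.

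For $Q=b_1z+b_2z^2+b_3z^3$, write $\|Q\|=\sum_j|b_j|L^j$. There is an absolute constant $c_0>0$ such that every nonzero $Q$ of this form has the following properties.
\begin{enumerate}
\item[(P1)] For each $\zeta\in\C$ there is a circle $|z|=s$, with $9L\le s\le9.5L$, on which $|Q-\zeta|\ge c_0\|Q\|$.
\item[(P2)] If $X\subset B_{10L}$ is connected and has diameter at least $L/2$, then $Q(X)$ has diameter at least $c_0\|Q\|$.
\item[(P3)] $|Q'|\le\|Q\|/(c_0L)$ in $B_{10L}$.
\end{enumerate}
To see this, scale so that $L=\|Q\|=1$ and use compactness, together with the fact that a nonconstant polynomial takes each value finitely often.

For $p,m\in\Z^2$ let
\[ f_p(y)=v(y)-4p\cdot y,\qquad P_m(z)=P(z)-4\bar mz. \]
Write $\kappa_m$ for the flow of $f_m$, and $\psi_m$ for its stream function. By \eqref{gauge}, $\kappa_m(y,y+e)=\kappa_v(y,y+e)+m\cdot e$. We only use $|p|,|m|\le2M$, where $M=O(1)$ is chosen in Lemma~\ref{critical}.

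Normalize $\psi_m$ to agree with $\psi$ on a face at the origin. By \eqref{close} there is a constant $C_1$, depending only on $C_0$, such that for $p\in m+\{0,1\}^2$
\begin{equation}\label{closem}
|f_p-\Re P_m(z)|\le C_1L,\qquad|4\psi_m-\Im P_m(z)|\le C_1L.
\end{equation}
Here $f_p$ and $\psi_m$ may be evaluated at any site or face of $B_{10L}$ within distance $2$ of $z$. We take $K=100C_1/c_0$. Since $\|P_m\|\ge KL$, the errors in \eqref{closem} are at most $c_0\|P_m\|/100$.

Rotating a steady function counterclockwise by a right angle and adding $1$ gives another steady function. Its flow is the rotated flow plus a constant vector. We use this symmetry to treat one direction in place of four.

\subsection{Streamlines and Level Lines}

Let $\nu_0=(0,0)$, $\nu_1=(1,0)$, $\nu_2=(1,1)$ and $\nu_3=(0,1)$, with subscripts modulo $4$, so that $\nu_j-\nu_{j-1}=e_j$. The flow of the affine function $4p\cdot y+j$ in direction $e$ is $(\nu_j-p)\cdot e$. Write
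\[ S_{p,j}=\{y:f_p(y)\ge j\}. \]
A directed edge $(y,y')$ \emph{leaves} $S_{p,j}$ if $y\in S_{p,j}$ and $y'\notin S_{p,j}$. An edge \emph{crosses} $S_{p,j}$ if it leaves this set in one of its two directions.

\begin{lemma}\label{monotone}
\begin{enumerate}
\item[(i)] If $(y,y')$ leaves $S_{p,j}$, then $\kappa_m(y,y')\ge0$ for both $m=p-\nu_j$ and $m=p-\nu_{j-1}$. If the edge is parallel to $e_j$, one of these two flows is positive.
\item[(ii)] If $\kappa_m(y,y+e_c)>0$, then $(y,y+e_c)$ leaves $S_{m+\nu_c,j}$ for some $j\equiv c\pmod4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The flow $\kappa_v(y,y')$ is nondecreasing in $v(y)$ and nonincreasing in $v(y')$. Compare $v$ with $4p\cdot y+j$ and with $4p\cdot y+j-1$. The two resulting flows differ by $e_j\cdot(y'-y)$.

(ii) For each of the four values of $c$ we have $h_c-h_{c+2}\le\nu_c\cdot e_c$. With $p=m+\nu_c$ and $y'=y+e_c$, this gives
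\[ h_c(f_p(y))-h_c(f_p(y'))\ge\kappa_m(y,y')>0 . \qedhere \]
\end{proof}

Fix $m$ and $k\in\Z$. The directed edges of $B_{8L}$ with $\psi_m(\text{left})\le k<\psi_m(\text{right})$ have equal indegree and outdegree at each interior site. Decompose them into cycles and paths ending at the boundary, which we call the \emph{streamlines} of $\kappa_m$ at level $k$. Every edge with positive flow lies on a streamline.

By Lemma~\ref{monotone}(i), a streamline never enters $S_{m+\nu_c,j}$ when $j\equiv c$. Hence
\begin{equation}\label{descend}
\text{along a streamline of $\kappa_m$, $f_p$ never exceeds an earlier value by more than $3$}
\end{equation}
for all four $p\in m+\{0,1\}^2$. By Lemma~\ref{monotone}(ii), no streamline is a cycle.

Similarly, for each edge of $B_{8L}$ leaving $S_{p,j}$, draw the dual edge from its left face to its right face. These dual edges decompose into the \emph{level lines} of $S_{p,j}$. By Lemma~\ref{monotone}(i),
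\begin{equation}\label{ascend}
\text{along a level line of $S_{p,j}$, both $\psi_{p-\nu_j}$ and $\psi_{p-\nu_{j-1}}$ are nondecreasing.}
\end{equation}
A cycle would cross an edge parallel to $e_j$, where one of the two strictly increases. So no level line is a cycle.

The next lemma is a discrete form of the argument principle.

\begin{lemma}\label{degree}
Let $m\in\{p-\nu_j,\,p-\nu_{j-1}\}$ and $k\in\Z$. At most three edges both cross $S_{p,j}$ and lie on a streamline of $\kappa_m$ at level $k$.
\end{lemma}

\begin{proof}
Tile the plane by squares of side $\frac12$ centered at the sites, the midpoints of edges, and the faces. Each corner of this tiling lies in one face and is closest to one site. Assign it the value $f_p(\text{site})+4i\psi_m(\text{face})$, and extend bilinearly on each square to a continuous map $F$.

Let $\zeta=j-\frac12+i(4k+2)$. On the square of a site, $\Re F$ is a constant integer. On the square of a face, $\Im F$ is a constant multiple of $4$. So neither kind of square contains a preimage of $\zeta$. On the square of an edge, $F$ is affine. This square contains a preimage exactly when the edge crosses $S_{p,j}$ and its two faces have $\psi_m\le k$ and $\psi_m>k$. The sign of the Jacobian records whether the flow leaves or enters $S_{p,j}$, so by Lemma~\ref{monotone}(i) all the signs agree.

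The number of preimages inside a circle is therefore the absolute value of the winding number of $F-\zeta$. On the circle given by (P1), this winding number equals that of $P_m-\zeta$, by \eqref{closem}. It is at most $3$.
\end{proof}

\begin{lemma}\label{count}
\begin{enumerate}
\item[(i)] For each $m$ and $k$, only $O(1)$ streamlines of $\kappa_m$ at level $k$ meet $B_{6L}$.
\item[(ii)] Only $O(L)$ edges of $B_{8L}$ parallel to $e_j$ cross $S_{p,j}$.
\item[(iii)] Only $O(1)$ level lines of $S_{p,j}$ meet $B_{6L}$.
\end{enumerate}
\end{lemma}

\begin{proof}
All values of $f_p$ and $\psi_m$ in $B_{10L}$ are $O(L)$.

(i) By Lemmas~\ref{monotone}(ii) and~\ref{degree}, the streamlines at level $k$ have $O(L)$ edges in total. Each one meeting $B_{6L}$ has at least $L$ edges.

(ii) By Lemma~\ref{monotone}(i), each such edge lies on a streamline for one of two values of $m$. Sum Lemma~\ref{degree} over $k$.

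(iii) Let $m=p-\nu_j$. Along a level line, $\Re P_m$ stays within $C_1L$ of $j$. If the line meets $B_{6L}$, then by (P2) and \eqref{closem}, $\psi_m$ increases by at least $L$ along it. By Lemma~\ref{degree}, the total increase over all level lines of $S_{p,j}$ is $O(L)$.
\end{proof}

A level line could still be long, by folding back and forth into parallel stripes. The following lemma rules this out.

\begin{lemma}\label{length}
Only $O(L)$ edges of $B_{5L}$ cross $S_{p,j}$.
\end{lemma}

\begin{proof}
By symmetry, and after subtracting a multiple of $4$, we may take $j=1$. Write $f=f_p$. By Lemma~\ref{count}(ii), it remains to count vertical edges.

Call a site $y$ \emph{plain} if $f(y)\in\{0,1\}$ and $-1\le f(y+e_1)\le2$. If $f(y)\in\{0,1\}$ and $y$ is not plain, then the horizontal edge $(y,y+e_1)$ crosses $S_{p,3}$ or $S_{p,-1}$. A vertical edge which crosses $S_{p,1}$ or has an endpoint in $\{f\in\{0,1\}\}$ either has both endpoints in this set, or crosses $S_{p,0}$ or $S_{p,2}$. By Lemma~\ref{count}(ii), each of these exceptions occurs $O(L)$ times. Hence the plain sites of $B_{5L}$ form $O(L)$ vertical runs, and all but $O(L)$ of the vertical edges crossing $S_{p,1}$ lie within a run.

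At a plain site, $\kappa_p(y,y+e_1)=f(y)$. Consider the faces immediately east of a run. On moving north past $y$, the function $\psi_p$ changes by $-f(y)$, while $\psi_{p-e_1}$ changes by $1-f(y)$. Suppose one level line crossed the run three times. Between the two outer crossings there would be sites with $f=0$ and sites with $f=1$. The two stream functions would then change in opposite directions, contradicting \eqref{ascend}. By Lemma~\ref{count}(iii), each run is crossed $O(1)$ times.
\end{proof}

\subsection{Critical Levels}

Call a site $x$ \emph{calm} if, for some $m$ with $|m|\le2M$, the flow $\kappa_m$ vanishes on every edge within distance $4$ of $x$. Neighboring calm sites have the same $m$. We now show that every site which is not calm lies at the height of a saddle of some $f_p$.

\begin{lemma}\label{critical}
There is a set $\mathcal G$ of $O(1)$ pairs $(p,g)\in\Z^2\times\Z$ and an absolute constant $C_2$ such that every site $x\in B_{4L}$ is calm or satisfies
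\begin{equation}\label{crit}
|f_p(x)-g|\le C_2\qquad\text{for some }(p,g)\in\mathcal G.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Omega$ be the lattice square $[-5L,5L]^2$. Mark $O(1)$ sites on its boundary, at spacing at most $\delta L$, where $\delta$ is a small absolute constant. For marked sites $b,b'$ let
\[ G_p(b,b')=\max_\gamma\,\min_{y\in\gamma}f_p(y), \]
where $\gamma$ ranges over lattice paths from $b$ to $b'$ in $\Omega$. Let $\mathcal G$ consist of all pairs $(p,G_p(b,b'))$ with $p\in[-M,M]^2$.

Suppose $x$ is not calm, and fix $m\in[-M,M]^2$. Then $x$ is joined to a streamline of $\kappa_m$ by a path of bounded length on which $\kappa_m=0$. By \eqref{flowgrad}, $f_m$ has bounded increments on this path. Follow the streamline backward and forward until it first meets the boundary of $\Omega$, at sites $s_m$ and $t_m$ respectively. By \eqref{descend}, for each $p\in m+\{0,1\}^2$ we have
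\begin{equation}\label{arms}
\begin{aligned}
f_p&\ge f_p(x)-C_2&&\text{on the path from $x$ to $s_m$},\\
f_p&\le f_p(x)+C_2&&\text{on the path from $x$ to $t_m$}.
\end{aligned}
\end{equation}

Along the streamline, $\Im P_m$ is constant up to the error in \eqref{closem}. So (P2) and \eqref{descend} give
\[ f_p(s_m)\ge f_p(x)+\tfrac12c_0\|P_m\|,\qquad f_p(t_m)\le f_p(x)-\tfrac12c_0\|P_m\| . \]
By (P3), if $\delta$ is small enough, $s_m$ is joined to a marked site by a boundary arc on which $f_p>f_p(x)$.

Now fix $p\in(-M,M]^2$, and let $m$ range over the four corners of the unit square $p-\{0,1\}^2$. The four points $s_m$ are distinct from the four points $t_m$. Suppose the two sets interlace, so that the boundary contains points $s,t,s',t'$ in this cyclic order. Move $s$ and $s'$ to marked sites $b$ and $b'$ along the arcs just described. These arcs avoid $t$ and $t'$, so the cyclic order is unchanged. By \eqref{arms}, $G_p(b,b')\ge f_p(x)-C_2$. Every path from $b$ to $b'$ meets the path from $t$ through $x$ to $t'$, so also $G_p(b,b')\le f_p(x)+C_2$. Thus \eqref{crit} holds.

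It remains to show that interlacing occurs for some $p$. If not, consider the vectors
\[ d_m=\frac{s_m}{|s_m|}-\frac{t_m}{|t_m|}. \]
Two finite disjoint subsets of a circle which do not interlace are strictly separated by a line. So on each unit square of values of $m$, the four vectors $d_m$ lie in an open half-plane. Their bilinear interpolation is therefore a continuous vector field on $[-M,M]^2$ with no zero.

On the other hand, let $m$ lie on the boundary of $[-M,M]^2$. In $\Omega$ we have $P_m(z)=-4\bar mz+O(L)$, with a constant independent of $M$. By \eqref{closem} and \eqref{arms}, the point $s_m$ lies within $O(L/M)$ of the ray from $x$ in direction $-m$, and $t_m$ lies within $O(L/M)$ of the ray in direction $m$. Since $|x|<4L$ and $|s_m|,|t_m|\ge5L$, for large $M$ we get
\[ m\cdot s_m\le-2L|m|,\qquad m\cdot t_m\ge2L|m|. \]
Hence $m\cdot d_m\le-\frac12|m|$. For large $M$, the interpolated field then has negative inner product with the position vector all along the boundary. By Brouwer's theorem it has a zero, which is a contradiction.
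\end{proof}

\subsection{Regions of Constant Flow}

So far we have not used the absence of rotors pointing at each other. It enters now. We denote the colors $1,2,3,0$ by their rotors E, N, W, S.

Suppose $\kappa_m$ vanishes on the four edges of a face. Add the four equations around the face, and use the identities
\[ h_1-h_2=1_{\mathrm E},\qquad h_2-h_3=1_{\mathrm N},\qquad h_3-h_4=1_{\mathrm W},\qquad h_4-h_1=1_{\mathrm S}-1 . \]
We obtain the following rule:
\begin{equation}\label{face}
\text{exactly one corner of the face has its rotor pointing counterclockwise along the face.}
\end{equation}
Thus the rotors match sites with faces, as dominoes do. In this language, a steady function gives a tiling of minimal height in the sense of Thurston \cite{Th}, and a monochromatic region is a brick wall. We need only two consequences of \eqref{face}, valid where $\kappa_m$ vanishes.

First, if the rotor at $y$ points to $y'$, then the rotor at $y'$ points straight ahead or to the right. A left turn would violate \eqref{face}, and a reversal is excluded because $v$ is steady.

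Second, consider a bichromatic horizontal edge with colors $(c,c')$, read from west to east. Call it a \emph{south kink} if $c'=\mathrm S$, a \emph{north kink} if $c=\mathrm N$, and \emph{rising} otherwise. By the previous paragraph, a rising edge has $c\in\{\mathrm S,\mathrm W\}$ and $c'\in\{\mathrm E,\mathrm N\}$. So two consecutive bichromatic edges in a row cannot both be rising.

\begin{lemma}\label{kink}
Let $(y,y+e_1)$ be a south kink, and suppose $\kappa_m$ vanishes on all edges of the two faces immediately below $y+e_1$. Then the edge $(y-e_2,\,y+e_1-e_2)$ has colors $(\mathrm E,\mathrm S)$.
\end{lemma}

\begin{proof}
Apply \eqref{face} to the face below the kink. Its northwest corner is not S, and its northeast corner is not W. Its southeast corner is not N, since the rotor above points to it. So its southwest corner is E. The southeast corner is now the target of both an east rotor and a south rotor. The first forces it to be E or S, and the second forces it to be S or W.
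\end{proof}

Thus a south kink starts a vertical line of south kinks, which continues until the flow changes. By symmetry, a north kink starts a line going north.

\begin{lemma}\label{segment}
A horizontal or vertical segment of calm sites in $B_{4L}$ contains $O(1)$ bichromatic edges.
\end{lemma}

\begin{proof}
By symmetry, it suffices to bound the number of south kinks in a horizontal segment. Its sites are calm for a common $m$, and $\psi_m$ has a constant value $k$ on the faces near it. By Lemma~\ref{kink}, each kink gives a pair $(\mathrm E,\mathrm S)$ in the row below.

From the S site $y$ of such a pair, move south for as long as Lemma~\ref{kink} applies. Along the way the color is S and the flow is zero, so $f_m$ is constant, and $\psi_m=k$ on the adjacent faces. By (P2) and \eqref{closem}, we stop within $L$ steps. At that point one of the two faces below has an edge with nonzero flow, and both faces have $\psi_m=k$. Going around this face to the first such edge, we reach a site $y^*\in B_{6L}$ on a streamline at level $k$ or $k-1$. It satisfies
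\[ f_m(y^*)=f_m(y)+O(1),\qquad y^*_1=y_1+O(1). \]
By Lemma~\ref{count}(i), only $O(1)$ streamlines can be reached in this way.

Suppose $y$ and $z$ lead to the same streamline, where $z_1>y_1$. Apply \eqref{descend} with $p=m$ and with $p=m+e_1$. It shows that the two numbers
\[ X=f_m(z)-f_m(y),\qquad Y=X-4(z_1-y_1) \]
are either both at most $C$ or both at least $-C$.

Let $J$ be the number of pairs $(\mathrm E,\mathrm S)$ between $y$ and $z$. Since the horizontal flow vanishes, $h_3(f_m)$ increases by $1$ after each site of color E or N, and is unchanged after each site of color S or W. Hence $X\ge4J-C$ and $Y\le-4J+C$. Therefore $J=O(1)$, and each streamline is reached from $O(1)$ kinks.
\end{proof}

\subsection{Proof of Proposition~\ref{structure}}

Call an edge a \emph{seam} if it crosses $S_{p,j}$ for some $(p,g)\in\mathcal G$ and some $j$ with $|j-g|\le C_2+1$. By Lemma~\ref{length}, there are $O(L)$ seams in $B_{5L}$.

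Consider a connected subgraph of $B_{4L}$ containing no seam. If one of its sites satisfies \eqref{crit}, then $f_p$ is constant on the subgraph, which is therefore monochromatic. Otherwise all its sites are calm, by Lemma~\ref{critical}.

Deleting the seams cuts the rows and columns of $B_{4L}$ into $O(L)$ segments. By the previous paragraph and Lemma~\ref{segment}, each segment contains $O(1)$ bichromatic edges. So the set $\mathcal Y$ of edges of $B_{4L}$ which are seams or bichromatic has size $O(L)$.

We claim that for $1\le t\le L$, every bichromatic edge $e$ meeting $B_{2L}$ has at least $ct$ edges of $\mathcal Y$ within distance $t$, where $c>0$ is absolute. We may assume that $t$ is large and that $e$ is horizontal.

If there is a seam within distance $t/2$ of $e$, follow its level line. This line is not a cycle, and every edge it crosses is a seam, so the claim holds. Otherwise, all sites in a disc of radius $t/2-2$ about $e$ are calm. If the row of $e$ contains a kink within distance $t/4$, then Lemma~\ref{kink} gives a line of at least $t/8$ bichromatic edges in this disc. If it contains no such kink, then $e$ is the only bichromatic edge in this part of its row. In that case each lattice square of radius less than $t/8$ centered at an endpoint of $e$ has two colors on its boundary, so its boundary contains a bichromatic edge. This proves the claim.

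Finally, choose a maximal family of bichromatic edges meeting $B_{2L}$, at mutual distance greater than $2t+2$. By the claim it has $O(L/t)$ members. Every site of $B_L$ within distance $t$ of a bichromatic edge is within distance $O(t)$ of a member of the family. Hence there are $O(tL)$ such sites. \qed

\section{Conjectures and Open Problems}

Our results give the location and order of size of the patches, but not their exact shapes. The square tilings of \cite{DD} suggest that the shapes are governed by a discrete harmonic function of the slope $p$, namely the saddle height of $f_p$.

\begin{question}
Is every limit of the pattern near $r\omega_0^{-1/2}$, rescaled by $\sqrt r$, a subdivision of a tiling of the plane by squares?
\end{question}

Theorem~\ref{main} omits two regions. One is the edge of the aggregate, which contains the four points corresponding to $\omega_0=\pm1$. The other is the central disc of radius $2r^{2/3}$. There the third differences of $w$ are no longer small, and can themselves be close to multiples of $4$. We expect this to produce further families of patches, corresponding to integer-valued harmonic polynomials of higher degree.

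\begin{question}
At a point where $\omega(x)$ is a Gaussian rational not in $\Lambda$, do the rotors form periodic patches of radius of order $\sqrt r$?
\end{question}

Our argument compares the odometer with the affine functions $4p\cdot y+j$. To extend it to other rational points, one would need a correspondingly rich family of periodic solutions.

\begin{thebibliography}{99}
\bibitem{DD} R. Dandekar and D. Dhar, Proportionate growth in patterns formed in the rotor-router model, \emph{J. Stat. Mech.} (2014), P11030.
\bibitem{FL} T. Friedrich and L. Levine, Fast simulation of large-scale growth models, \emph{Random Structures Algorithms} \textbf{42} (2013), 185--213.
\bibitem{FU} Y. Fukai and K. Uchiyama, Potential kernel for two-dimensional random walk, \emph{Ann. Probab.} \textbf{24} (1996), 1979--1992.
\bibitem{Kleber} M. Kleber, Goldbug variations, \emph{Math. Intelligencer} \textbf{27} (2005), 55--63.
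\bibitem{KS} G. Kozma and E. Schreiber, An asymptotic expansion for the discrete harmonic potential, \emph{Electron. J. Probab.} \textbf{9} (2004), 1--17.
\bibitem{Lawler} G. F. Lawler, \emph{Intersections of Random Walks}, Birkh\"auser, 1991.
\bibitem{Lev} L. Levine, \emph{Limit Theorems for Internal Aggregation Models}, Ph.D. thesis, University of California, Berkeley, 2007. arXiv:0712.4358.
\bibitem{LPS} L. Levine, W. Pegden and C. K. Smart, Apollonian structure in the Abelian sandpile, \emph{Geom. Funct. Anal.} \textbf{26} (2016), 306--336.
\bibitem{LP09} L. Levine and Y. Peres, Strong spherical asymptotics for rotor-router aggregation and the divisible sandpile, \emph{Potential Anal.} \textbf{30} (2009), 1--27.
\bibitem{LP10} L. Levine and Y. Peres, Scaling limits for internal aggregation models with multiple sources, \emph{J. Anal. Math.} \textbf{111} (2010), 151--219.
\bibitem{LP17} L. Levine and Y. Peres, Laplacian growth, sandpiles, and scaling limits, \emph{Bull. Amer. Math. Soc.} \textbf{54} (2017), 355--382.
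\bibitem{Ost} S. Ostojic, Patterns formed by addition of grains to only one site of an abelian sandpile, \emph{Physica A} \textbf{318} (2003), 187--199.
\bibitem{PS13} W. Pegden and C. K. Smart, Convergence of the Abelian sandpile, \emph{Duke Math. J.} \textbf{162} (2013), 627--642.
\bibitem{PS20} W. Pegden and C. K. Smart, Stability of patterns in the Abelian sandpile, \emph{Ann. Henri Poincar\'e} \textbf{21} (2020), 1383--1399.
\bibitem{Th} W. P. Thurston, Conway's tiling groups, \emph{Amer. Math. Monthly} \textbf{97} (1990), 757--773.
\end{thebibliography}

\end{document}
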